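\documentclass[twoside]{amsart}

\usepackage{latexsym,amssymb}

\def\demo{{\it Proof. }}
\def\QED{\hfill$\Box$}

\newtheorem{Theorem}{\indent \sc Theorem}[section]
\newtheorem{Lemma}[Theorem]{\indent \sc Lemma}
\newtheorem{Corollary}[Theorem]{\indent \sc Corollary}
\newtheorem{Example}[Theorem]{\indent \sc Example}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\SL}{{\rm SL}}

\begin{document}

\title[Gorenstein ideals of deviation two]
{\Large The linkage class of Gorenstein ideals \\ of deviation two}
\author{Claude}
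\date{Autonomous unpublished manuscript}

\thanks{AMS 2020 {\it Mathematics Subject Classification}. Primary 13C40;
Secondary 13H10, 13D02, 17B25, 17B67.}

\begin{abstract}
We determine, in equicharacteristic zero, the heights in which all
Gorenstein prime ideals of deviation two are licci: this happens exactly
in height at most seven. The positive result covers all generically
complete intersection ideals. The examples in higher height answer a
question of Guerrieri, Ni and Weyman.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a regular local ring and let $I$ be a Cohen--Macaulay
$R$-ideal of height $g$ with $n$ minimal generators. The difference $n-g$
is the {\it deviation} of $I$. One calls $I$ {\it strongly
Cohen--Macaulay} when its non-zero Koszul homology modules are
Cohen--Macaulay, and {\it licci} when finitely many links lead from $I$
to a complete intersection.

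There are two main sources of strongly Cohen--Macaulay ideals. The first
is linkage: C. Huneke \cite{H} proved that the property is constant on
even linkage classes, so that licci ideals have it. The second is a small
number of generators. L. Avramov and J. Herzog \cite{AH} established it
in deviation at most two. A. Corso and C. Polini \cite{CP} characterized
it, through the depths of the powers of $I$, when $n=\ell+1$ and $I$
satisfies $G_\ell$, where $\ell\geq g+1$ is the analytic spread. Their
first case, $\ell=g+1$, concerns generically complete intersection
ideals of deviation two. Strongly Cohen--Macaulay ideals need not be
licci (see for example \cite{J}), and one would like to know how far the
second source is accounted for by the first.

The critical case is that of Gorenstein ideals of deviation two. By a
theorem of E. Kunz \cite{Ku} they are the first Gorenstein ideals after
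the complete intersections. They are linked to almost complete
intersections, so that {\it every} ideal in their linkage class is
strongly Cohen--Macaulay. They are licci in height three \cite{W,BE}. They
are licci in height four as well: this was shown for generically complete
intersections by W. Vasconcelos and R. Villarreal \cite{VV}, after work of
Herzog and M. Miller \cite{HM}, and the generic assumption was removed in
\cite{CGNW}. The examples of Huneke and B. Ulrich \cite{HU1} in odd height
are also licci. L. Guerrieri, X. Ni and J. Weyman \cite[8.4]{GNW2}
conjecture that the same holds in height at most six, where the diagram
$E_{g+2}$ that they attach to the problem is of finite type. They ask
whether there is any non-licci Gorenstein ideal of deviation two in
height seven or more.

Our purpose is to locate the boundary, which turns out not to be the one
between finite and infinite type. We prove that if $R$ contains $\QQ$,
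then a Gorenstein ideal of deviation two and height at most seven is licci
as soon as it is generically a complete intersection, or merely
generically syzygetic (see Theorem~\ref{main}). On the other hand, there
are non-licci Gorenstein primes of deviation two in every height at least
eight (see Theorem~\ref{examples}). This settles the question for prime
ideals in equicharacteristic zero. We do not know whether the generic
assumption can be dropped in height seven.

The idea of enlarging the generators of $I$ to a vector in a
representation of a Kac--Moody algebra, so that links come from the group
action and a unit coordinate forces $I$ to be licci, is due to Guerrieri,
Ni and Weyman in height three \cite{GNW1}; see also \cite{CGNW,GNW2}. The
difficulty is to find the unit when the representation is infinite
dimensional. We attach to $I$ a bundle of Lie algebras of type $E_8$, and
we show that a singularity of this bundle would produce a simple Lie
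superalgebra missing from V. Kac's list. Our example of height nine is a
ring well known in eleven-dimensional supergravity \cite{BN,C,M}. The one
of height eight is obtained from it by a change of rings.

\section{The main result}

All rings in this section contain $\QQ$. We begin with Koszul homology.
Given an ideal $I=(f_1,\ldots,f_n)$ of grade $g$ in a Noetherian ring $R$,
let $F=R^n$ have basis $e_1,\ldots,e_n$ and put $f=\sum f_ie_i^*\in F^*$.
We write $\iota_\varphi$ for contraction with $\varphi\in F^*$, so that
$\iota_f$ is the Koszul differential on $\wedge F$, and $H_i=H_i(f)$ for
the homology. Let $U={\rm Spec}\,R\setminus V(I)$, covered by the sets
$U_i={\rm Spec}\,R_{f_i}$, and let $Z$ be the kernel of
$f\colon F\otimes\cO_U\to\cO_U$. Let $\kappa\in H^1(U,Z)$ be the class of
the cocycle $e_j/f_j-e_i/f_i$. The connecting maps of the sequences
\[
0\rightarrow\wedge^{k+1}Z\longrightarrow\wedge^{k+1}F\otimes\cO_U
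\longrightarrow\wedge^kZ\rightarrow0
\]
are, up to sign, multiplication by $\kappa$. As $H^q(U,\cO_U)=0$ for
$1\leq q\leq g-2$, we obtain isomorphisms
\begin{equation}\label{kappa}
\kappa^q\colon H_{k-q}\stackrel{\simeq}{\longrightarrow}H^q(U,\wedge^kZ)
\qquad{\rm for}\quad 1\leq q\leq g-2,\quad k\geq0,
\end{equation}
where $H_i=0$ for $i<0$.

The ideal $I$ is {\it syzygetic} if the map ${\rm Sym}_2(I)\to I^2$ is
injective or, equivalently, if the map $H_1\to F/IF$ is injective
\cite{SV}. It is {\it generically syzygetic} if this holds at its minimal
primes. Complete intersections are syzygetic.

Suppose that $R$ is a local Gorenstein ring. We call $(f,\Delta)$ a {\it
Gorenstein pair of length $n$} if $g=n-2$, the ring $R/I$ is Gorenstein,
and $\Delta=\sum_{i<j}\Delta_{ij}e_i\wedge e_j$ is a cycle whose class
generates $H_2$. The first lemma gathers what we need about such pairs.

\begin{Lemma}\label{koszul}
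Let $R$ be a local Gorenstein ring and let $I=(f_1,\ldots,f_n)$ be an
ideal of height $g=n-2$ with $R/I$ Cohen--Macaulay.
\begin{itemize}
\item[$(${\it a}$)$]
$H_0,H_1,H_2$ are maximal Cohen--Macaulay $R/I$-modules and the other
$H_i$ vanish. Moreover $H_2\simeq\omega_{R/I}$, and multiplication
identifies $H_1$ with ${\rm Hom}(H_1,H_2)$.
\item[$(${\it b}$)$]
If $\fc=(f_3,\ldots,f_n)$ has height $g$, then $z\mapsto z_{12}$ induces
an isomorphism $H_2\simeq(\fc:I)/\fc$.
\item[$(${\it c}$)$]
If $(f,\Delta)$ is a Gorenstein pair, $\dim R=g$ and $I$ is syzygetic,
then $H_1$ is generated by the cycles $\iota_\varphi\Delta$ with
$\varphi\in F^*$.
\end{itemize}
\end{Lemma}
\demo For $(${\it a}$)$ see \cite{AH} and \cite{He}. Part $(${\it b}$)$
holds because $H_2(f)=H_2(f_1,f_2;R/\fc)$. For $(${\it c}$)$, let
$z\in H_1$ be orthogonal to all $\iota_\varphi\Delta$. Since $H_3=0$, in
$H_2$ we have $0=\iota_\varphi(z\wedge\Delta)=\varphi(z)\Delta$. Hence
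$\varphi(z)\in I$ for all $\varphi$, and $z=0$ because $I$ is syzygetic.
We conclude by Matlis duality. \QED

\medskip

By $(${\it a}$)$, the modules $H_i$ commute with factoring out a sequence
that is regular on $R$ and on $R/I$. So Gorenstein pairs are preserved by
this operation, as they are by flat local maps of Gorenstein rings.

Next we fix some Lie theory, for which we refer to \cite[22.4]{FH} and
\cite{K2}. Let $V=\QQ^9$ with basis $e_1,\ldots,e_9$, and let
$V_n=\langle e_1,\ldots,e_n\rangle$. The split Lie algebra of type $E_8$
has a ${\mathbb Z}/3$-grading
\[
\fg=\fg_0\oplus\fg_1\oplus\fg_2=\fsl(V)\oplus\wedge^3V\oplus\wedge^6V,
\]
in which the bracket $\fg_1\times\fg_1\to\fg_2$ is the exterior product.
Put
\[
\fa=\bigoplus_{j\in{\mathbb Z}}\fa_j\subset\fg[s,s^{-1}],\qquad
\fa_j=\fg_{j\bmod3}\,s^j,\qquad t=s^{-3}.
\]
The element $\frac13{\rm diag}(1,\ldots,1,-8)$ has eigenspaces
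$\fg(j)\subset\fg_{j\bmod3}$, with $-3\leq j\leq3$. Sending $x\in\fg(j)$
to $xs^j$ identifies $\fg[t,t^{-1}]$ with $\fa$.

Let $B$ be a ring and let $f\in V^*\otimes B$ have a unit coordinate,
with kernel $Z\subset V\otimes B$. Define
\[
\fn_f=(\wedge^3Z)s\oplus(\wedge^6Z)s^2\oplus(Z\otimes f)s^3,
\]
\[
\fq_f=(\fa_{<0}\otimes B)\oplus
\{\xi\in\fsl(V)\otimes B\mid\xi Z\subset Z\}\oplus\fn_f.
\]
For $f=e_9^*$ the module $\fq_f$ is exactly $\fg\otimes B[t]$, and any
$f$ is a translate of $e_9^*$ under $\SL_9(B)$. So $\fq_f$ is always a Lie
algebra over $B[t]$ isomorphic to $\fg\otimes B[t]$.

The usual central extension $\fa\oplus\QQ c$ is the affine Lie algebra of
type $E_9=E_8^{(1)}$. We take this vector space decomposition to be graded
and $\SL(V)$-equivariant. Eight of the simple roots are those of
$\fsl(V)$. The ninth gives a copy ${\mathfrak s}$ of $\fsl_2$ with
lowering operator $(e_1\wedge e_2\wedge e_3)s$. Let $L$ be the basic
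representation, that is, the irreducible module generated by a vector $v$
with $cv=v$ that is killed by the standard lift of $\fg[t]$. It is
integrable, and the grading of $\fa$ induces a grading
$L=\bigoplus_{j\geq0}L_j$ with finite dimensional pieces. One has
\begin{equation}\label{low}
L_0=V^*,\qquad v=e_9^*,\qquad L_1=\wedge^2V,\qquad
(\theta s)\,\varphi=\iota_\varphi\theta
\end{equation}
for $\theta\in\wedge^3V$ and $\varphi\in V^*$. Indeed, $L_1$ is a non-zero
quotient of $\wedge^3V\otimes V^*$. This has two irreducible summands, and
the one generated by $(e_1\wedge e_2\wedge e_3)\otimes e_9^*$ maps to zero.

For $5\leq n\leq9$, the subalgebra $\fa^{(n)}$ generated by $\fsl(V_n)$
and ${\mathfrak s}$ has type $E_n$, where $E_5=D_5$. The vector $e_n^*$ is
a highest weight vector for $\fa^{(n)}$, and so generates an irreducible
$\fa^{(n)}$-module $L^{(n)}\subset L$. Its pieces of degree $0$ and $1$
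are $V_n^*$ and $\wedge^2V_n$.

We shall use the completions
\[
\widehat L_B=\prod_{j\geq0}L_j\otimes B,\qquad
\widehat\fa_B=(\fa_{\leq0}\otimes B)\oplus\prod_{j>0}\fa_j\otimes B,\qquad
G(B)=\exp\Big(\prod_{j>0}\fa_j\otimes B\Big),
\]
and likewise $\widehat L^{(n)}_B$. The group $G(B)$ acts on
$\widehat L_B$ and on $\widehat\fa_B$. Each $\xi\in\widehat\fa_B$ acts on
$\widehat L_B$, and for $\gamma\in G(B)$ the operators
$\gamma\xi\gamma^{-1}$ and ${\rm Ad}(\gamma)\xi$ differ by a scalar. For
$f$ as above,
\begin{equation}\label{stab}
\{\xi\in\widehat\fa_B\mid\xi f\in Bf\}=\fq_f\qquad{\rm and}\qquad
\fn_f\,f=0.
\end{equation}
It suffices to check this for $f=v$, where it follows from
$(yt^k)(xt^{-k})v=k(x,y)v$ for $k>0$ and $x,y\in\fg$.

The group $\SL_2$ with Lie algebra ${\mathfrak s}$ acts on
$\widehat L_B$ too, because it preserves the finite dimensional sum of the
weight spaces along each root string. By (\ref{low}), these sums include
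the lines $\QQ e_j^*$ for $j\geq4$ and the planes
$\langle e_1^*,e_2\wedge e_3\rangle$, $\langle e_2^*,e_3\wedge e_1\rangle$,
$\langle e_3^*,e_1\wedge e_2\rangle$. So if $w\in\widehat L_B$ has
components $w_0=f$ and $w_1=\Delta$, then $\SL_2$ fixes the coordinates
$f_j$ for $j\geq4$ and acts by left multiplication on
\begin{equation}\label{matrix}
\left(\begin{array}{ccc}
f_1&f_2&f_3\\ \Delta_{23}&\Delta_{31}&\Delta_{12}
\end{array}\right).
\end{equation}

Finally, let $L^{[2]}\subset L\otimes L$ be the submodule generated by
$v\otimes v$. We say that $w\in\widehat L_B$ is {\it pure} if all graded
components of $w\otimes w$ lie in $L^{[2]}\otimes B$. Purity is preserved
by $\SL_9(B)$, $\SL_2(\QQ)$ and $G(B)$. The degree one part of $L^{[2]}$
is spanned by the tensors
$\iota_\varphi\theta\otimes\varphi+\varphi\otimes\iota_\varphi\theta$.
Hence a pure vector satisfies $\iota_{w_0}w_1=0$.

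\begin{Lemma}\label{links}
Let $(R,\fm)$ be a local Gorenstein ring and let $5\leq n\leq9$. Let
$w\in\widehat L^{(n)}_R$ be a pure vector such that $(w_0,w_1)$ is a
Gorenstein pair of length $n$, with ideal $I$. If some coordinate of $w$
is a unit, then $I$ is licci.
\end{Lemma}
\demo Call a pure vector {\it admissible} if its first two components
form a Gorenstein pair whose ideal is not licci. We show that an
admissible $w$ vanishes modulo $\fm$.

By prime avoidance, for $\tau$ in a Zariski dense subset of $\SL_n(\QQ)$
the pair $(f,\Delta)$ of $\tau w$ is such that $\fc=(f_3,\ldots,f_n)$ has
height $n-2$. By Lemma~\ref{koszul}$(${\it b}$)$, the link $J=\fc:I$ equals
$(\fc,\Delta_{12})$. It is proper since $I\neq\fc$. Set
$B=R/(f_4,\ldots,f_n)$. For $\sigma$ in a dense subset of $\SL_2(\QQ)$,
the pair $(f',\Delta')$ of $\sigma\tau w$ is such that $f_3'$ is regular
on $B$. Write $I'=(f_1',\ldots,f_n')$ and $\fc'=(f_3',f_4,\ldots,f_n)$.
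Then $J=(\fc',\Delta_{12}')$.

As $\Delta$ is a cycle, the $2\times2$ minors of (\ref{matrix}) vanish in
$B$. Thus $f_3f_i'=f_3'f_i$ in $B$ for $i\leq3$. In the total ring of
fractions of $B$ we have $IB=f_3(JB)^{-1}$, and therefore
$I'B=f_3'(JB)^{-1}$. This says that $I'=\fc':J$. The ideal $J$ is not a
complete intersection, so $I'$ is proper and linked to $J$. In particular
$I'$ is Cohen--Macaulay \cite{PS} and not licci. By purity $\Delta'$ is a
cycle, and by Lemma~\ref{koszul}$(${\it b}$)$ it generates
$H_2(f')\simeq J/\fc'$. So $\sigma\tau w$ is admissible.

Let $\overline w$ be the image of $w$ modulo $\fm$. By iteration, for each
$r$ the equation
\[
(\sigma_r\tau_r\cdots\sigma_1\tau_1\overline w)_0=0
\]
holds on a dense subset of $(\SL_2(\QQ)\times\SL_n(\QQ))^r$. Being
polynomial, it holds identically. The graded dual of $L^{(n)}$ is
irreducible, so it is spanned by the translates of its degree zero piece
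under such products. Hence $\overline w=0$. \QED

\medskip

We now construct the vector to which Lemma~\ref{links} will be applied.

\begin{Lemma}\label{frame}
Let $R$ be a Noetherian ring, let $f_1,\ldots,f_9$ generate an ideal of
grade seven and let $\Delta\in\wedge^2F$ be a cycle. Put
$\theta_i=f_i^{-1}e_i\wedge\Delta$. There are elements
\[
\gamma_i=\exp(\theta_is+\mbox{terms of higher degree})\in G(R_{f_i})
\]
with $\gamma_i^{-1}\gamma_j\in\exp\fn_f$ on $U_i\cap U_j$. The vectors
$\gamma_if$ glue to a pure vector $w\in\widehat L_R$ with $w_0=f$ and
$w_1=\Delta$.
\end{Lemma}
\demo Let $N=\exp\fn_f$, and let $G^k\subset G$ consist of the
exponentials of elements of order at least $k$ in $s$. Start with
$\gamma_i=\exp(\theta_is)$. Since $\iota_f\theta_i=\Delta$, we have
$\theta_j-\theta_i\in\wedge^3Z$, and so $\gamma_i^{-1}\gamma_j\in NG^2$.

Suppose that $\gamma_i^{-1}\gamma_j\in NG^k$ for some $k\geq2$. The
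subgroup $NG^{k+1}$ is normal in $NG^k$, with quotient
$(\fa_k\otimes\cO_U)/(\fn_f)_k$. The images of the $\gamma_i^{-1}\gamma_j$
form a $1$-cocycle of this vector bundle. For $k=2$ the bundle is
$\wedge^5Z$, whose first cohomology is $H_4=0$ by (\ref{kappa}). For $k=3$
its first cohomology embeds in $H^2(U,Z)=0$. For $k\geq4$ the bundle is
trivial. So the cocycle is a coboundary, and after multiplying the
$\gamma_i$ on the right by elements of $G^k$ we have
$\gamma_i^{-1}\gamma_j\in NG^{k+1}$. This process converges.

By (\ref{stab}) the pure vectors $\gamma_if$ agree on overlaps. Their
coordinates lie in $H^0(U,\cO_U)=R$, and (\ref{low}) gives
$w_1=\iota_f\theta_i=\Delta$. \QED

\medskip

Keep this notation. Let ${\mathcal Q}$ be the sheaf on $U$ whose sections
over an affine open subset ${\rm Spec}\,B$ of $U_i$ are
\[
\{\xi\in\widehat\fa_B\mid\xi w\in Bw\}={\rm Ad}(\gamma_i)\,\fq_f.
\]
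It is the direct image of a vector bundle $\cE$ of rank $248$ on
$U\times{\rm Spec}\,\QQ[t]$. This is a bundle of Lie algebras of type
$E_8$, obtained by gluing the $\fq_f$ along the automorphisms
${\rm Ad}(\gamma_i^{-1}\gamma_j)$. The Gorenstein property translates into
the vanishing of its middle cohomology.

\begin{Lemma}\label{middle}
Let $T$ be an $R[t]$-algebra that is a local Gorenstein ring of dimension
seven, and suppose that $(f,\Delta)$ is a Gorenstein pair over $T$. Pull
$\cE$ back to the punctured spectrum $W$ of $T$. Then $H^3(W,\cE)=0$. If
the cycles $\iota_\varphi\Delta$ generate $H_1(f;T)$, then also
$H^2(W,\cE)=0$.
\end{Lemma}
\demo Filter $\fq_f$ by the $\cO_U[t]$-submodules generated by the elements
of degree at least $j$. This filtration is stable under $N$, so it passes
to $\cE$. Its factors $\cG_j$ are the pullbacks of
$(\fq_f)_j/t(\fq_f)_{j+3}$. They and their cohomology on $W$ are as
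follows, with Koszul homology taken over $T$.
\[
\begin{array}{c|ccccccc}
j&-3&-2&-1&0&1&2&3\\ \hline
\cG_j&\wedge^7Z&\wedge^2Z&\wedge^5Z&Z\otimes Z^*&\wedge^3Z&\wedge^6Z&Z\\
H^2(\cG_j)&0&H_0&0&0&H_1&0&0\\
H^3(\cG_j)&0&0&H_2&0&H_0&0&0
\end{array}
\]
Here $\cG_{-2}=\wedge^3F/\wedge^3Z$ and $\cG_{-1}=\wedge^6F/\wedge^6Z$ are
identified by means of $\iota_f$, and $\cG_{-3}=Z^*\simeq\wedge^7Z$. The
cohomology is read off from (\ref{kappa}), using for $j=0$ the sequence
$0\to Z\to Z\otimes F^*\to Z\otimes Z^*\to0$.

The gluing maps are $1+{\rm ad}((\theta_j-\theta_i)s)$, up to terms
raising the filtration by at least two. The cocycle $\theta_j-\theta_i$
represents $\kappa\Delta\in H^1(\cG_1)$. So in the spectral sequence of
the filtration, the first differential $H^q(\cG_j)\to H^{q+1}(\cG_{j+1})$
is, up to sign, the bracket with $\kappa\Delta$. For $j=-2$ and $j=1$ this
bracket is the exterior product, again up to sign. By (\ref{kappa}), both
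differentials
\[
H^2(\cG_{-2})\longrightarrow H^3(\cG_{-1}),\qquad
H^3(\cG_1)\longrightarrow H^4(\cG_2)
\]
are therefore the map $H_0\to H_2$ given by multiplication by
$\pm\Delta$. This map is bijective. It follows that $H^3(W,\cE)=0$, and
that $H^2(W,\cE)$ is a subquotient of the cokernel of
$H^1(\cG_0)\to H^2(\cG_1)$.

A section $z\otimes\varphi$ of $\cG_0$ acts on $\cG_1$ as
$z\wedge\iota_\varphi$. Since $\iota_\varphi\kappa\in H^1(\cO_W)=0$, the
class $\kappa\otimes\varphi\in H^1(\cG_0)$ is sent to
$\pm\kappa\,\iota_\varphi(\kappa\Delta)=\pm\kappa^2\iota_\varphi\Delta$.
This proves the second assertion. \QED

\medskip

The next lemma is the heart of the argument. It is a freeness criterion
that requires much less vanishing than the one of G. Horrocks \cite{Ho},
from whom we borrow the passage from a bundle to a free complex.

\begin{Lemma}\label{free}
Let $(S,\fm,k)$ be a regular local ring of dimension $d$ with punctured
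spectrum $W$. Let $\cE$ be a vector bundle of Lie algebras on $W$ with
nondegenerate Killing form and generic fiber of type $E_8$. Let $a\geq1$ be
an integer with $d>4a$. If $H^i(W,\cE)=0$ for $a<i<d-1-a$, then $\cE$ is a
free $\cO_W$-module.
\end{Lemma}
\demo The truncation $\tau^{\leq a}{\bf R}\Gamma(W,\cE)$ has finitely
generated cohomology. We represent it by a minimal finite complex $C$ of
free $S$-modules, indexed cohomologically. Then $C$ restricts to $\cE$ on
$W$, and
\[
{\bf R}\Gamma_\fm(C)\simeq(\tau^{>a}{\bf R}\Gamma(W,\cE))[-1]
\]
has no cohomology in degrees below $d-a$. Now a minimal finite free
complex whose first non-zero term lies in degree $-b$ has its first
non-zero local cohomology in degree $d-b$. Hence $C$ is concentrated in
degrees $-a,\ldots,a$.

Let $P$ be a tensor product of $r$ factors, each equal to $C$ or $C^*$.
Then $H^i_\fm(P)=0$ for $i<d-ra$. As $d>4a$, the restriction map
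\[
H^0(P)\longrightarrow H^0(W,P)
\]
is bijective for $r\leq3$ and injective for $r=4$. In other words, a
tensor on $\cE$ with at most three indices extends to $C$, and an identity
between tensors on $C$ with at most four indices holds up to homotopy if
it holds on $\cE$.

Thus the bracket extends to a map $C\otimes C\to C$, which is
skew-symmetric and satisfies the Jacobi identity up to homotopy. Its
Killing form, defined by the trace in the homotopy category of finite free
complexes, gives a map $C\to C^*$. This is a homotopy equivalence, because
its inverse on $W$ extends. So we can form the Casimir operator
$\Omega=\sum{\rm ad}\,x_\alpha\otimes{\rm ad}\,x^\alpha$ on $C\otimes C$,
where $\sum x_\alpha\otimes x^\alpha$ is the tensor inverse to the Killing
form. The symmetric square of the adjoint representation of $E_8$ has three
summands, of dimensions $1$, $3875$ and $27000$. On them $\Omega$ has the
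eigenvalues $-1$, $-1/5$ and $1/30$. If $\pi$ denotes the symmetry of
$C\otimes C$, it follows that, up to homotopy,
\begin{equation}\label{casimir}
\textstyle(\Omega+1)(\Omega+\frac15)(\Omega-\frac1{30})(1+\pi)=0.
\end{equation}

Put ${\mathfrak L}=C\otimes_S\overline k$, graded by the parity of the
cohomological degree. Its differential is zero, so homotopic maps become
equal. Hence ${\mathfrak L}$ is a finite dimensional Lie superalgebra with
nondegenerate Killing form, it satisfies (\ref{casimir}), and
\[
\dim{\mathfrak L}_{\rm even}-\dim{\mathfrak L}_{\rm odd}
={\rm rank}\,\cE=248.
\]
By Kac's classification \cite[2.3 and 2.4]{K1}, a Lie superalgebra with
nondegenerate Killing form over an algebraically closed field of
characteristic zero is an orthogonal direct sum of simple ideals. Each of
these is a Lie algebra or one of $\fsl(p|q)$ with $p\neq q$,
$\mathfrak{osp}(p|2q)$, $F(4)$ and $G(3)$.

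If $x$ and $y$ were non-zero homogeneous elements of two different
summands, then $\Omega$ would kill $(1+\pi)(x\otimes y)\neq0$,
contradicting (\ref{casimir}). So ${\mathfrak L}$ is simple. For the four
families just listed, the even dimension minus the odd dimension is
\[
\textstyle(p-q)^2-1,\qquad\frac12(p-2q)(p-2q-1),\qquad8,\qquad3.
\]
None of these equals $248$, since $249$ is not a square and
$21\cdot22<496<22\cdot23$. Therefore ${\mathfrak L}_{\rm odd}=0$. Then $C$
has no terms of odd degree, its differential vanishes, and
$\cE\simeq C^0\otimes\cO_W$. \QED

\begin{Lemma}\label{unit}
Let $R$ be a regular local ring and let $(f,\Delta)$ be a Gorenstein pair
of length nine whose ideal $I$ is generically syzygetic. Then any vector
$w$ as in Lemma~\ref{frame} has a unit coordinate.
\end{Lemma}
\demo We may complete $R$, and so assume that $R=k[[y_1,\ldots,y_m]]$. Let
$M$ be the module of global sections of $\cE$. It is a finitely generated
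reflexive $R[t]$-module, locally free off $V(I)$, and it inherits the Lie
bracket. We first prove that $M$ is projective.

\noindent\underline{\it Step {\rm 1:}} $M$ is free at $\fp R[t]$ for every
prime $\fp$ of $R$. The elements of $\fn_f$ are ad-nilpotent and lie in
$s\,\fg\otimes\cO_U[s]$. So the automorphisms
${\rm Ad}(\gamma_i^{-1}\gamma_j)$ also glue the trivial bundles with fiber
$\fg$ to a bundle $\cE'$ on $U\times{\rm Spec}\,\QQ[s]$. It is trivial
along $s=0$, and where $s\neq0$ it is the pullback of $\cE$ under
$t=s^{-3}$. With $M'=H^0(\cE')$ we get an exact sequence
\[
0\rightarrow M'/sM'\longrightarrow\fg\otimes R\longrightarrow H^1(\cE')
\stackrel{s}{\longrightarrow}H^1(\cE')\rightarrow0.
\]
The $R[s]$-module $H^1(\cE')=H^2_I(M')$ is finitely generated, by
Grothendieck's finiteness theorem \cite[9.5.2]{BS}. So the surjection $s$
is injective, and $M'/sM'$ is free over $R$. Thus $M'$ is free at
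$(\fp,s)$, hence at $\fp R[s]$. The claim follows by flat descent.

\noindent\underline{\it Step {\rm 2:}} $M$ is projective. Otherwise let
${\mathfrak P}$ be a minimal prime of its non-free locus. Put
$S=R[t]_{\mathfrak P}$ and $\fp={\mathfrak P}\cap R$. Then $I\subset\fp$,
and by Step 1
\[
d=\dim S={\rm ht}\,\fp+1\geq8.
\]
The module $M$ defines a bundle on the punctured spectrum of $S$, which we
still call $\cE$. Its Killing form is nondegenerate in codimension one,
hence everywhere.

Choose $z_1,\ldots,z_{d-7}$ regular on $S$ and on $S/IS$. For
$7\leq r\leq d$ let $W_r$ be the punctured spectrum of
$S/(z_1,\ldots,z_{d-r})$. Suppose that $H^i(W_r,\cE)=0$ for some $r<d$ and
$1\leq i\leq r-2$. Then $z_{d-r}$ is surjective on $H^i(W_{r+1},\cE)$ and
injective on $H^{i+1}(W_{r+1},\cE)$. Both modules have finite length, so
both vanish. Lemma~\ref{middle} gives $H^3(W_7,\cE)=0$, and we deduce that
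\[
H^i(W_d,\cE)=0\qquad{\rm for}\quad3\leq i\leq d-4.
\]
If $d\geq9$, Lemma~\ref{free} applies with $a=2$.

If $d=8$, then $\fp$ is a minimal prime of $I$, so $I_\fp$ is syzygetic.
Lemma~\ref{koszul}$(${\it c}$)$ and Lemma~\ref{middle} now give
$H^2(W_7,\cE)=0$, whence $H^2(W_8,\cE)=0$. As $\cE\simeq\cE^*$, local
duality yields $H^5(W_8,\cE)=0$. So Lemma~\ref{free} applies with $a=1$.

In both cases the reflexive module $M_{\mathfrak P}$ is free, a
contradiction.

\noindent\underline{\it Conclusion$:$} Since $M$ is projective,
$H^1(U,{\mathcal Q})=H^2_I(M)=0$. Let $D=\partial/\partial y_l$. On $U_i$
we have
\[
Dw=(D\gamma_i)\gamma_i^{-1}w+\gamma_i(Df),
\]
and $Df\in(\fsl(V)\otimes R_{f_i})f$. Therefore $Dw\in\xi_iw+R_{f_i}w$ for
some $\xi_i\in\widehat\fa_{R_{f_i}}$. The differences $\xi_j-\xi_i$ form a
cocycle of ${\mathcal Q}$. So we may adjust the $\xi_i$ to glue to an
element $\xi\in\widehat\fa_R$, and then
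\[
Dw=\xi w+\lambda w\qquad\mbox{for some }\lambda\in H^0(U,\cO_U)=R.
\]
Every coordinate of $\xi w$ is a finite $R$-linear combination of
coordinates of $w$. So the coordinates of $w$ generate a non-zero ideal
that is stable under all partial derivatives. In characteristic zero this
must be the unit ideal. \QED

\medskip

We can now assemble the proof. Smaller heights are reduced to height seven
by adjoining variables.

\begin{Theorem}\label{main}
Let $R$ be a regular local ring containing $\QQ$. Let $I$ be a Gorenstein
$R$-ideal of height $g\leq7$ that can be generated by $g+2$ elements. If
$I$ is generically syzygetic, for instance if $I$ is generically a complete
intersection, then $I$ is licci.
\end{Theorem}
\demo For $g\leq2$ the ideal is a complete intersection. Otherwise set
$n=g+2$ and choose a Gorenstein pair $(f,\Delta)$ of length $n$ for $I$.
If $n=9$, combine Lemmas~\ref{frame}, \ref{unit} and \ref{links}.

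Let $5\leq n\leq8$. Grade $\fa$ and $L$ by the root lattice modulo the
roots of $\fa^{(n)}$, placing $e_n^*$ in degree zero. The component of $L$
of degree zero is $L^{(n)}$. Indeed, $\fa^{(n)}$ kills the highest weight
vector $e_{n+1}^*$ of $L^{(n+1)}$. So the weight spaces of $L^{(n+1)}$
reached by using the additional lowering operator exactly once add up to
the $\fa^{(n)}$-module generated by $e_n^*$, and the claim follows by
descending induction.

Put $R'=R[x_{n+1},\ldots,x_9]$ and $f'=f+\sum_{j>n}x_je_j^*$. Give $x_j$
the degree opposite to that of $e_j^*$. Then $f'$ and the elements
$\theta_is$ attached to $(f',\Delta)$ have degree zero. So all the
corrections in the proof of Lemma~\ref{frame} can be chosen of degree zero,
and we obtain a pure vector $w'\in\widehat L_{R'}$ of degree zero.

The Koszul homology of $f'$ is that of $f$. Hence, after localizing $R'$
at its homogeneous maximal ideal, $(f',\Delta)$ is a Gorenstein pair with
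generically syzygetic ideal. By Lemma~\ref{unit}, $w'$ has a coordinate
outside that maximal ideal. Setting the $x_j$ equal to zero, we get a pure
vector $w\in\widehat L^{(n)}_R$ with $w_0=f$, $w_1=\Delta$ and a unit
coordinate. Now Lemma~\ref{links} applies. \QED

\section{The examples}

We show that Theorem~\ref{main} fails from height eight on. We work over
$\CC$ and use the following criterion of Huneke and Ulrich
\cite[5.13]{HU2}. Let $I$ be a homogeneous Cohen--Macaulay ideal of height
$g$ and initial degree $\delta$ in a polynomial ring. If all shifts in the
last module of its minimal free resolution are at most $(g-1)\delta$, then
$I$ is not licci locally at the homogeneous maximal ideal.

Let $V(\mu)$ denote the irreducible representation of ${\rm Spin}(11)$ of
highest weight $\mu$; all of these are self-dual. We need the weights
$\omega_1=(1,0,0,0,0)$, $\omega_2=(1,1,0,0,0)$ and
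$\omega_5=(\frac12,\ldots,\frac12)$. The vector representation
$E=V(\omega_1)$ acts by Clifford multiplication on the $32$-dimensional
spin representation $\Sigma=V(\omega_5)$, which carries an invariant
symplectic form. The quadrics in the polynomial ring $P=\CC[\Sigma]$
decompose as
\[
P_2=V(\omega_1)\oplus V(\omega_2)\oplus V(2\omega_5).
\]
The first two summands give quadratic maps $q\colon\Sigma\to E$ and
$\Delta\colon\Sigma\to\wedge^2E$. The components of $q$ are the forms
$q_e(\lambda)=\langle e\lambda,\lambda\rangle$, for $e\in E$. Let $K$ be the
ideal generated by these eleven quadrics and put $A=P/K$. By Kostant's
theorem on highest weight orbits, the components of $q$ and $\Delta$
together define the ring $\bigoplus_kV(k\omega_5)$, which has dimension
$16$.

Physicists call $A$ the ring of eleven-dimensional pure spinors, and most
of the next lemma is known. See \cite{BN} for the Hilbert series, \cite{C}
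for the decomposition into representations, and \cite{BN,M} for the
desingularization used below. The syzygies of $A$ are determined by
computer in \cite{M}. We give a proof that can be checked by hand.

\begin{Lemma}\label{spinors}
The ring $A$ is a Gorenstein domain of dimension $23$ whose singular locus
has dimension at most $16$. One has $\omega_A\simeq A(-16)$, and the
$h$-vector of $A$ is $(1,9,34,66,66,34,9,1)$. The conormal module $K/K^2$
is Cohen--Macaulay.
\end{Lemma}
\demo Let ${\mathbb G}$ be the variety of isotropic planes $W\subset E$,
with tautological bundle ${\mathcal W}$ and
$\cO(-1)=\wedge^2{\mathcal W}$. It has dimension $15$ and canonical bundle
$\cO(-8)$. The spaces $\Sigma_W=\{\lambda\mid W\lambda=0\}$ form a
homogeneous bundle of rank $8$, with total space $Y$. For the standard
plane $W$, the space $\Sigma_W$ is the spin representation of
${\rm Spin}(7)$, with weights
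$(\frac12,\frac12,\pm\frac12,\pm\frac12,\pm\frac12)$. In particular the
bundle has determinant $\cO(-4)$. The symmetric algebra of $\Sigma_W^*$ is
the tensor product of the polynomials in an invariant quadric $\rho$ with
the harmonic polynomials, which are irreducible in each degree. By the
Borel--Weil--Bott theorem, $\cO_Y$ has no higher cohomology and
\[
B=H^0(Y,\cO_Y)=\bigoplus_{i,j\geq0}V(i\omega_2+j\omega_5),
\]
the summand indexed by $(i,j)$ having degree $2i+j$.

Being a domain, $B$ is generated by $V(\omega_5)$ and $V(\omega_2)$. The
weight spaces of ${\rm Sym}_2(\Sigma)$ with weights $(1,1,*,*,*)$ add up to
${\rm Sym}_2(\Sigma_W)$. So $\Delta$ restricts on $\Sigma_W$ to a non-zero
map with values in $\wedge^2W$, namely $\rho$. Consequently $P\to B$ is
surjective. Moreover $W$ can be recovered from $\Delta(\lambda)$ if this is
non-zero. Hence the proper map $Y\to X={\rm Spec}\,B$ identifies
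$Y_0=\{\rho\neq0\}$ with an open subset of $X$ whose complement has
dimension at most $16$. So $X$ has dimension $23$ and rational
singularities, and $B$ is Cohen--Macaulay. The canonical bundle of $Y$ is
the pullback of $\cO(-4)$, and $\rho$ is a section of the pullback of
$\cO(-1)$. Thus $\rho^4$ is a volume form on $Y_0$, of degree $8+8$. This
shows that $\omega_B\simeq B(-16)$.

Since $B_2$ does not contain $V(\omega_1)$, the ring $B$ is a quotient of
$A$. We claim that $A=B$. The multiplication map from
$V(\omega_1)\otimes P_1=V(\omega_1+\omega_5)\oplus V(\omega_5)$ to $P_3$ is
injective. On the first summand this holds because $P$ is a domain. The
second summand gives the covariant $q(\lambda)\lambda$. It is non-zero when
$\lambda$ is the sum of a highest and a lowest weight vector, since
$q(\lambda)$ is then not isotropic. Therefore
\[
\dim A_3=5984-352=4224+1408=\dim B_3,
\]
and $A$ agrees with $B$ up to degree three.

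Let $x_\alpha$ and $x^\alpha$ be dual bases of $\mathfrak{so}(11)$. On
$V(\mu)\otimes V(\nu)$, the eigenspace of $\sum x_\alpha\otimes x^\alpha$
for the eigenvalue $(\mu,\nu)$ is $V(\mu+\nu)$. The multiplication
$V(\omega_2)\otimes A_1\to A_3$ factors through $V(\omega_2+\omega_5)$, and
$(\omega_2,\omega_5)=1$. So the identity
\[
\textstyle\sum(x_\alpha u)(x^\alpha h)=k\,uh\qquad
{\rm for}\quad u\in V(\omega_2)\subset A_2,\quad h\in A_k
\]
holds for $k=1$, and then for all $k$ by the Leibniz rule. Suppose that
$A_k=B_k$. Each summand $V(\mu)$ of $A_k$ has $(\omega_2,\mu)=k$, so the
identity shows that $V(\omega_2)V(\mu)$ is a quotient of $V(\omega_2+\mu)$.
As $A_{k+2}/V(\omega_2)A_k=V((k+2)\omega_5)$, we get
$\dim A_{k+2}\leq\dim B_{k+2}$. This proves the claim. The $h$-vector is
symmetric and ends in degree $23-16=7$, so it is determined by the
dimensions of $A_0,\ldots,A_3$.

It remains to treat $K/K^2$, the cokernel of $H_1\to A\otimes E$. For
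$e\in W$ the differential of $q_e$ vanishes along $\Sigma_W$. Hence on
$Y_0$ the rank two bundle defined by $H_1$ is the pullback of
${\mathcal W}$. By the Borel--Weil theorem,
\[
{\rm Hom}_A(H_1,A)=H^0(Y_0,{\mathcal W}^*)
=\bigoplus_{i,j\geq0}V(\omega_1+i\omega_2+j\omega_5);
\]
negative powers of $\rho$ do not contribute, as they give non-dominant
weights. This torsion-free module is generated by $V(\omega_1)$. So
$A\otimes E^*\to{\rm Hom}_A(H_1,A)$ is a surjection of maximal
Cohen--Macaulay modules. Its kernel is maximal Cohen--Macaulay, and so is
the dual of that kernel, which is $K/K^2$. \QED

\medskip

The next lemma allows us to lower the height by one. It is the algebraic
form of a fact familiar in supergravity: the field equations have no
solutions, other than gauge ones, whose momentum is not isotropic. The use
of Clifford algebras goes back to \cite{BEH}.

\begin{Lemma}\label{perfect}
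Let $e\in E$ be non-isotropic and let $Q=P/(q_e)$. Then $A$ has finite
projective dimension over $Q$.
\end{Lemma}
\demo Let $\overline A$ be an Artinian reduction of $A$ and let $x$ be a
general linear form. The Macaulay expansions of $\dim\overline A_k$ for
$k=2,3,4$ are
\[
\textstyle34=\binom82+\binom61,\qquad66=\binom83+\binom52,\qquad
66=\binom74+\binom63+\binom52+\binom11.
\]
Green's theorem \cite{G} bounds $\dim(\overline A/x\overline A)_k$ by the
same sums with the upper indices lowered by one, that is, by $26$, $41$ and
$31$. So the maps $x\colon\overline A_{k-1}\to\overline A_k$ have ranks at
least $1,8,25,35$ for $k=1,\ldots,4$. By duality they have ranks at least
$25,8,1$ for $k=5,6,7$. Hence $\overline A/x\overline A$ has length at most
$220-103=117$, and the Koszul homology of $x$ on $\overline A$ has total
length at most $2\cdot117$. Each of the other eight variables at most
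doubles this length. Thus the Betti numbers of $A$ over $P$ add up to at
most $2^9\cdot117<2^{16}$.

Half of this sum comes from even and half from odd homological degrees.
By the Shamash construction \cite{E}, every Betti number of $A$ over $Q$ is
therefore less than $2^{15}$. If the minimal $Q$-resolution were infinite,
it would eventually be given by a matrix factorization of $q_e$ without
unit entries \cite{E}, of size $r$ with $0<r<2^{15}$. The linear parts of
the two matrices would make $\CC^{2r}$ a module over the Clifford algebra
of $q_e$. But $q_e$ is nondegenerate of rank $32$, so this is a full matrix
algebra of size $2^{16}$, a contradiction. \QED

\begin{Theorem}\label{examples}
For every $g\geq8$ there is a Gorenstein prime ideal $I$ of height $g$ in a
polynomial ring over $\CC$, minimally generated by $g+2$ quadrics, that is
not licci locally at the homogeneous maximal ideal. Moreover
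\begin{itemize}
\item[$(${\it a}$)$]
for $g=8$ one can choose $I$ so that $I/I^2$ is not Cohen--Macaulay;
\item[$(${\it b}$)$]
for $g=9$ one can choose $I$ so that $I/I^2$ is Cohen--Macaulay.
\end{itemize}
\end{Theorem}
\demo By Lemma~\ref{spinors}, the resolution of $P/K$ has length nine and
ends in $P(-16)$. Since $16=(9-1)\cdot2$, the criterion applies to $K$, and
this proves $(${\it b}$)$.

By Lemma~\ref{perfect}, $A$ is a perfect $Q$-module of grade eight. As
$\omega_Q=Q(-30)$ and $\omega_A=A(-16)$, its minimal resolution has the
form
\begin{equation}\label{res}
0\rightarrow Q(-14)\longrightarrow\cdots\longrightarrow Q(-2)^{10}
\longrightarrow Q.
\end{equation}
Let $\Lambda\subset\Sigma$ be a general subspace of dimension $16$ on which
$q_e$ vanishes. Let $R=\CC[\Lambda]$, which is a $Q$-algebra, and put
$I=KR$. The special orthogonal group of $q_e$ acts transitively on the
$30$-dimensional quadric ${\rm Proj}\,Q$. By Kleiman's transversality
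theorem \cite{Kl}, the scheme ${\rm Proj}\,R/I$ has dimension at most
$15+22-30=7$, and its singular locus has dimension at most $15+15-30=0$.
In particular $I$ has grade at least eight. The resolution of a perfect
module stays exact under any change of rings that does not lower the grade
\cite[3.5]{BV}. So tensoring (\ref{res}) with $R$ gives the minimal
resolution of $R/I$. Thus $I$ is Gorenstein of height eight, with ten
quadratic generators. The graded ring $R/I$ is normal by Serre's criterion,
so $I$ is prime. Since $14=(8-1)\cdot2$, the ideal $I$ is not licci.

Comparing Hilbert series in (\ref{res}), we find that the $h$-polynomial of
$R/I$ is that of $A$ divided by $1+z$. So its $h$-vector is
$(1,8,26,40,26,8,1)$. The Euler characteristic of the Koszul complex of $I$
is the series with denominator $(1-z)^8$ and numerator
\[
(1-z)^2(1+z)^{10}=1+8z+26z^2+40z^3+15z^4+\cdots.
\]
As $H_2=(R/I)(-6)$, the module $H_1$ has $26-15=11$ minimal generators of
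degree four. Since $H_1$ is torsion-free over $R/I$, the sequence
$0\to H_1\to(R/I)^{10}\to I/I^2\to0$ is exact. If $I/I^2$ were
Cohen--Macaulay, dualizing would show that the self-dual module $H_1$ has
at most ten generators. This proves $(${\it a}$)$.

For arbitrary $g>8$, add to $I$ a further $g-8$ quadrics of rank three in
disjoint sets of new variables. The resulting ideal is a Gorenstein prime
of deviation two with last shift $2(g-1)$, so the criterion applies again.
\QED

\medskip

Theorems~\ref{main} and \ref{examples} together give the announced
boundary.

\begin{Corollary}
For an integer $g\geq3$, consider the Gorenstein ideals of height $g$ and
deviation two in regular local rings containing $\QQ$. The following
statements are equivalent:
\begin{itemize}
\item[$(${\it a}$)$] all those that are generically complete intersections
are licci;
\item[$(${\it b}$)$] all those that are prime are licci;
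\item[$(${\it c}$)$] $g\leq7$.
\end{itemize}
\end{Corollary}

We close by returning to the ideals of \cite{CP}. By Theorem~\ref{main},
the Gorenstein ones with $\ell=g+1\leq8$, in a regular local ring
containing $\QQ$, are licci. This bound is sharp as well.

\begin{Example}
{\rm Cut the variety of Theorem~\ref{examples}$(${\it a}$)$ by seven
general hyperplanes. We obtain $110$ reduced points in ${\mathbb P}^8$,
whose ideal is Gorenstein and generated by ten quadrics. Localize it at the
homogeneous maximal ideal. It is generically a complete intersection but
not a complete intersection, so $\ell=9$ by \cite{CN}. Thus it satisfies
$G_\ell$ with $\ell=g+1$ and $n=\ell+1$, and every ideal in its linkage
class is strongly Cohen--Macaulay. Its last shift is still $14$, so that
class contains no complete intersection.}
\end{Example}

\begin{thebibliography}{99}

\bibitem{AH} L. Avramov and J. Herzog, The Koszul algebra of a codimension
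$2$ embedding, Math. Z. {\bf 175} (1980), 249--260.

\bibitem{BN} N. Berkovits and N. Nekrasov, The character of pure spinors,
Lett. Math. Phys. {\bf 74} (2005), 75--109.

\bibitem{BS} M. Brodmann and R. Sharp, {\it Local Cohomology}, Cambridge
University Press, 1998.

\bibitem{BV} W. Bruns and U. Vetter, {\it Determinantal Rings}, Lecture
Notes in Math. {\bf 1327}, Springer, 1988.

\bibitem{BE} D. Buchsbaum and D. Eisenbud, Algebra structures for finite
free resolutions, and some structure theorems for ideals of codimension
$3$, Amer. J. Math. {\bf 99} (1977), 447--485.

\bibitem{BEH} R.-O. Buchweitz, D. Eisenbud and J. Herzog, Cohen--Macaulay
modules on quadrics, in Lecture Notes in Math. {\bf 1273}, Springer, 1987,
58--116.

\bibitem{C} M. Cederwall, Towards a manifestly supersymmetric action for
$11$-dimensional supergravity, arXiv:0912.1814.

\bibitem{CGNW} T. Chmiel, L. Guerrieri, X. Ni and J. Weyman, Structure
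theorems for Gorenstein ideals of codimension four with small number of
generators, arXiv:2503.08813.

\bibitem{CP} A. Corso and C. Polini, Strongly Cohen--Macaulay ideals of
small second analytic deviation, arXiv:math/0210038.

\bibitem{CN} R. Cowsik and M. Nori, On the fibres of blowing up, J. Indian
Math. Soc. {\bf 40} (1976), 217--222.

\bibitem{E} D. Eisenbud, Homological algebra on a complete intersection,
with an application to group representations, Trans. Amer. Math. Soc.
{\bf 260} (1980), 35--64.

\bibitem{FH} W. Fulton and J. Harris, {\it Representation Theory},
Springer, 1991.

\bibitem{G} M. Green, Restrictions of linear series to hyperplanes, and
some results of Macaulay and Gotzmann, in Lecture Notes in Math.
{\bf 1389}, Springer, 1989, 76--86.

\bibitem{GNW1} L. Guerrieri, X. Ni and J. Weyman, An ADE correspondence for
grade three perfect ideals, arXiv:2407.02380.

\bibitem{GNW2} L. Guerrieri, X. Ni and J. Weyman, Generic models of licci
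ideals parametrized by Schur functors, arXiv:2506.09598.

\bibitem{He} J. Herzog, {\it Komplexe, Aufl\"osungen und Dualit\"at in der
lokalen Algebra}, Habilitationsschrift, Regensburg, 1974.

\bibitem{HM} J. Herzog and M. Miller, Gorenstein ideals of deviation two,
Comm. Algebra {\bf 13} (1985), 1977--1990.

\bibitem{Ho} G. Horrocks, Vector bundles on the punctured spectrum of a
local ring, Proc. London Math. Soc. {\bf 14} (1964), 689--713.

\bibitem{H} C. Huneke, Linkage and the Koszul homology of ideals, Amer. J.
Math. {\bf 104} (1982), 1043--1062.

\bibitem{HU1} C. Huneke and B. Ulrich, Divisor class groups and
deformations, Amer. J. Math. {\bf 107} (1985), 1265--1303.

\bibitem{HU2} C. Huneke and B. Ulrich, The structure of linkage, Ann. of
Math. {\bf 126} (1987), 277--334.

\bibitem{J} M. Johnson, Linkage and sums of ideals, Trans. Amer. Math.
Soc. {\bf 350} (1998), 1913--1930.

\bibitem{K1} V. Kac, Lie superalgebras, Adv. Math. {\bf 26} (1977), 8--96.

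\bibitem{K2} V. Kac, {\it Infinite Dimensional Lie Algebras}, third
edition, Cambridge University Press, 1990.

\bibitem{Kl} S. Kleiman, The transversality of a general translate,
Compositio Math. {\bf 28} (1974), 287--297.

\bibitem{Ku} E. Kunz, Almost complete intersections are not Gorenstein
rings, J. Algebra {\bf 28} (1974), 111--115.

\bibitem{M} M. Movshev, Geometry of a desingularization of
eleven-dimensional gravitational spinors, arXiv:1105.0127.

\bibitem{PS} C. Peskine and L. Szpiro, Liaison des vari\'et\'es
alg\'ebriques I, Invent. Math. {\bf 26} (1974), 271--302.

\bibitem{SV} A. Simis and W. Vasconcelos, The syzygies of the conormal
module, Amer. J. Math. {\bf 103} (1981), 203--224.

\bibitem{VV} W. Vasconcelos and R. Villarreal, On Gorenstein ideals of
codimension four, Proc. Amer. Math. Soc. {\bf 98} (1986), 205--210.

\bibitem{W} J. Watanabe, A note on Gorenstein rings of embedding
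codimension three, Nagoya Math. J. {\bf 50} (1973), 227--232.

\end{thebibliography}

\end{document}
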